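\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\DeclareMathOperator{\Br}{Br}

\begin{document}

\title[Forms with arbitrary singularities]{Rational zeros of forms in many variables \\ with arbitrary singularities}
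\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Birch's theorem gives the Hasse principle for a form of degree $d$ whose singular locus has large codimension. We show that for an irreducible form it suffices to impose this condition on a single polar of degree greater than $d/2$, and that the threshold $d/2$ is best possible. We also prove Colliot-Th\'el\`ene's conjecture for all geometrically integral, non-conical quartic hypersurfaces of large dimension over $\QQ$, outside one explicit family.
\end{abstract}

\maketitle

Overview. Let $F \in \QQ[x_1, \ldots, x_n]$ be an irreducible form of degree $d$, about whose singularities nothing is assumed. We prove that the non-singular zeros of $F$ satisfy the Hasse principle and weak approximation, unless $F$ is a polynomial in a bounded number of forms of degree at most $d/2$. The latter possibility is excluded as soon as, for some $\ba \in \CC^n$ and some $e > d/2$, the degree $e$ portion of $F(\ba + \bx)$ has a singular locus of large codimension. In this shape the result extends to systems. The proof maps the variety onto one of bounded dimension, treats the fibres by the circle method, and treats the base geometrically. For quartic forms we also analyse the remaining case. As far as we know, general results which allow an arbitrary singular locus were previously available only in degree at most three.

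\section{Introduction}
Let $\bF = (F_1, \ldots, F_R)$ be a system of forms in $\QQ[x_1, \ldots, x_n]$. We study the rational solutions of the equations
\begin{equation}
\label{main system}
F_r(x_1, \ldots, x_n) = 0 \ \ (1 \leq r \leq R),
\end{equation}
and we write $V_{\bF}$ for the affine variety which they define. A zero of $\bF$ is \emph{non-singular} if the Jacobian matrix of $\bF$ has rank $R$ there. We say that $\bF$ satisfies the \emph{smooth Hasse principle with weak approximation} if the following holds. Given non-singular zeros $\bx_v \in \QQ_v^n$, one for each place $v$ of $\QQ$, and a finite set of places $S$, there are rational zeros arbitrarily close to $\bx_v$ for all $v \in S$.

For a system $\bG = (G_1, \ldots, G_r)$ of forms of the same degree $\ell \geq 2$, let $V^*_{\bG}$ be the set of points of $\CC^n$ at which the Jacobian matrix has rank less than $r$. Its codimension is the \emph{Birch rank} $\cB(\bG)$. The basic result on (\ref{main system}) is due to B. J. Birch, with weak approximation made explicit by C. M. Skinner.

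\begin{thm}[\cite{B2, Sk}]
\label{Birch}
Let $\bF$ be a system of $R$ forms of degree $d \geq 2$ with $\cB(\bF) > R(R+1)(d-1)2^{d-1}$. Then $\bF$ satisfies the smooth Hasse principle with weak approximation.
\end{thm}

This was extended to forms of unequal degrees by W. M. Schmidt \cite{S}, and by T. D. Browning and D. R. Heath-Brown \cite{BHB}. For a single form, the bound needed for the smooth Hasse principle has been lowered by T. D. Browning and S. Prendiville \cite{BP}, by O. Marmon and P. Vishe \cite{MV} for quartics, and recently by Y. Diao and L. Wurzinger \cite{DW1, DW2}. All of these results require the Birch rank, or the closely related $h$-invariant, to be large. The same is true of the theorem of A. Bik, J. Draisma and A. Snowden \cite{BDS} on the Zariski density of the rational zeros of forms of odd degree. None of them applies to a form of the shape $U_1V_1 + U_2V_2$, for example, however many variables it has.

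A conjecture of J.-L. Colliot-Th\'el\`ene \cite{CT} predicts that the Brauer--Manin obstruction accounts for all failures of the Hasse principle and weak approximation on smooth projective models of rationally connected varieties. It places no restriction on the singular locus, and so one would like a version of Theorem \ref{Birch} which places none either. For cubic forms this was achieved by M. Swarbrick Jones \cite{SJ}, who proved weak approximation on the smooth locus of every geometrically integral, non-conical cubic hypersurface of dimension at least $17$. The direct analogue of his theorem is false in every degree $d \geq 4$ (see Section \ref{sec concln}). Our purpose is to find the statement which replaces it.

Given a form $F$ of degree $d$ and a point $\ba \in \CC^n$, we write
$$
F(\ba + \bx) = \sum_{e \geq 0} F^{[e]}_{\ba}(\bx),
$$
where $F^{[e]}_{\ba}$ is homogeneous of degree $e$. This is the \emph{polar} of $F$ of degree $e$ at $\ba$. For $e \leq d$ it is a constant multiple of the derivative of order $d-e$ of $F$ in the direction $\ba$. We let $\bF^{[e]}_{\ba}$ be the system formed by the polars of degree $e$ of $F_1, \ldots, F_R$. Our main result is as follows.

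\begin{thm}
\label{main thm}
Let $e \geq 2$, and let $\bF = (F_1, \ldots, F_R)$ be a system of rational forms with
$$
e \leq \deg F_r < 2e \ \ (1 \leq r \leq R),
$$
such that $V_{\bF}$ is irreducible over $\QQ$. Suppose that for some $\ba \in \CC^n$ the Birch rank $\cB(\bF^{[e]}_{\ba})$ is sufficiently large in terms of $e$ and $R$. Then the following hold.

$(1)$ The system $\bF$ has a non-singular zero over every $\QQ_p$. If all the degrees are odd, it also has one over $\mathbb{R}$.

$(2)$ The system $\bF$ satisfies the smooth Hasse principle with weak approximation.
\end{thm}

When all the forms have degree $e$, we have $\bF^{[e]}_{\ba} = \bF$, and the hypothesis is of the same kind as in Theorem \ref{Birch}. For larger degrees it allows $V_{\bF}$ to be very singular. Consider $F = U_1V_1 + U_2V_2$, where the $V_i$ have degree $e$ and the $U_i$ are non-zero of a smaller positive degree. Then $\cB(F) \leq 4$. However, $F^{[e]}_{\ba}$ differs from $U_1(\ba)V_1 + U_2(\ba)V_2$ by a form of bounded Birch rank, so the theorem applies whenever $F$ is irreducible and $\cB(V_1, V_2)$ is large. We show in Proposition \ref{prop sharp} that the condition $\deg F_r < 2e$ cannot be relaxed.

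For a single form we obtain a description of all possible counterexamples.

\begin{thm}
\label{thm dichotomy}
For each $d \geq 2$ there is a constant $C(d)$ with the following property. Let $F$ be an irreducible rational form of degree $d$, in any number of variables. Then either conclusions $(1)$ and $(2)$ of Theorem \ref{main thm} hold for $F$, or $F$ is a polynomial over $\QQ$ in at most $C(d)$ rational forms of degree at most $d/2$.
\end{thm}

In particular, an irreducible form of odd degree has a Zariski dense set of rational zeros unless it is composed in this way. When $d = 3$ the forms of degree at most $d/2$ are linear, and we recover the result of \cite{SJ} over $\QQ$, without its explicit bound. When $d = 4$ we can go further.

\begin{thm}
\label{thm quartic}
There is an absolute constant $n_0$ with the following property. Let $n > n_0$, and let $X \subseteq \PP^{n-1}_{\QQ}$ be a geometrically integral quartic hypersurface $F = 0$ which is not a cone. Then one of the following holds.

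$(i)$ The form $F$ satisfies the smooth Hasse principle with weak approximation.

$(ii)$ We have $F = c_1Q_1^2 + c_2Q_2^2 + f(L_1, \ldots, L_s)$, and on every smooth projective model of $X$ the rational points are dense in the Brauer--Manin set.

$(iii)$ We have $F = c_1Q_1^2 + f(L_1, \ldots, L_s)$.

\noindent Here $c_i \in \QQ^{\times}$, the $Q_i$ are quadratic forms, $f$ is a quartic form, the $L_i$ are linear forms, all rational, and $s \leq n_0$.
\end{thm}

The Brauer--Manin obstruction does occur in case $(ii)$, for arbitrarily large $n$. We do not resolve case $(iii)$. It contains varieties stably birational to any given del Pezzo surface of degree two, and for these the conjecture is open. We also stress that our constants are very large, so that we do not improve on the known results for non-singular forms.

Our starting point is the regularization process of Schmidt \cite{S}, which has since been developed by B. Cook and \'A. Magyar \cite{CM} and by T. Ananyan and M. Hochster \cite{AH}, among others. It writes $\bF = \boldsymbol{\Phi}(\bG)$, where $\bG$ is a system of boundedly many forms of large rank. If one only wants a zero of $\bF$, it is enough to solve $\bG = \mathbf{0}$, but the zeros found in this way are usually singular. We use instead all the fibres of $\bG$, and show that every suitable rational zero of $\boldsymbol{\Phi}$ can be lifted. The hypothesis on the polars then forces the equations $\boldsymbol{\Phi} = \mathbf{0}$ to be linear in $R$ of their variables. The circle method was combined with a fibration argument in \cite{SJ} as well.

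The paper is arranged as follows. Section \ref{sec reg} contains the regularization, and Section \ref{sec fibres} the lifting of rational points. Theorems \ref{main thm} and \ref{thm dichotomy} are proved in Section \ref{sec proofs}, and Theorem \ref{thm quartic} in Section \ref{sec quartic}. In Section \ref{sec concln} we give examples which show the limits of these results.

The letter $p$ always denotes a prime and $v$ a place of $\QQ$, with $\QQ_{\infty} = \mathbb{R}$. We write $|\cdot|_v$ for the maximum norm. We often use the following consequence of the implicit function theorem: a smooth $\QQ_v$-point of an irreducible variety over $\QQ$ can be moved, by an arbitrarily small amount, into any given non-empty Zariski open subset.

\section{Regularization of a system of forms}
\label{sec reg}

The \emph{$h$-invariant} of a rational form $G$ of degree $\ell \geq 2$ is the least $h \geq 0$ such that $G = U_1V_1 + \ldots + U_hV_h$ with rational forms $U_i, V_i$ of positive degree. We need three results from the literature. The first is contained in work of B. Baily and A. Lampert \cite{BL}, who obtain a linear bound. It also follows by combining \cite{AH} with \cite{LZ}.

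\begin{lem}[\cite{BL}]
\label{lem h}
The $h$-invariant of a rational form $G$ of degree $\ell \geq 2$ is bounded in terms of $\ell$ and $\cB(G)$.
\end{lem}

The second is Brauer's theorem, in a form which is uniform in $p$.

\begin{lem}[\cite{Br, LS}]
\label{lem Brauer}
There is an integer $\beta(d,m) \geq m$ such that, for every $p$, any $m$ forms of positive degree at most $d$ over $\QQ_p$ in more than $\beta(d,m)$ variables have a common non-trivial zero.
\end{lem}

The third comes from the circle method. For a system $\bU$, we write $\bU_{\ell}$ for the subsystem of forms of degree $\ell$, and we put $\cB(\bU_{\ell}) = +\infty$ if this subsystem is empty.

\begin{thm}[{\cite[Theorem 1.2]{BHB}}]
\label{thm BHB}
Let $\bU$ be a system of at most $m$ integral forms in $N$ variables, of degrees at most $d$ and not all linear, and let $D$ be the sum of their degrees. Suppose that the linear forms in $\bU$ are linearly independent, and that $N$ and $\cB(\bU_{\ell})$ $(2 \leq \ell \leq d)$ are sufficiently large in terms of $d$ and $m$. Let $M \in \mathbb{N}$, let $\mathbf{m}_0 \in \ZZ^N$, and let $\mathfrak{B} \subseteq [-1,1]^N$ be a box. Then, as $P \to \infty$,
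$$
\# \{ \bz \in P\mathfrak{B} \cap (\mathbf{m}_0 + M\ZZ^N) : \bU(\bz) = \mathbf{0} \} = (\sigma + o(1)) P^{N-D},
$$
where $\sigma$ is the product of the local densities. We have $\sigma > 0$ if $\bU$ has a non-singular real zero in the interior of $\mathfrak{B}$, and a non-singular zero in $\mathbf{m}_0 + M\ZZ_p^N$ for every $p$.
\end{thm}

For each $d$ we fix a non-decreasing function $\rho_d : \mathbb{N} \to \mathbb{N}$ such that Theorem \ref{thm BHB} applies when $N$ and all the $\cB(\bU_{\ell})$ are at least $\rho_d(m)$, and such that
\begin{equation}
\label{def rho}
\rho_d(m) \geq \beta(d,m) + m + 1.
\end{equation}

\begin{defn}
A system $\bG = (G_1, \ldots, G_m)$ of rational forms of positive degrees $\ell_1, \ldots, \ell_m \leq d$ is \emph{regular} if its linear forms are linearly independent and $\cB(\bG_{\ell}) \geq \rho_d(m)$ for $2 \leq \ell \leq d$.
\end{defn}

The next proposition is a version of Schmidt's regularization. We include the proof, since we need the conclusion in terms of the Birch rank.

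\begin{prop}
\label{prop reg}
There is a constant $C(d,R)$ such that, for any rational forms $F_1, \ldots, F_R$ of positive degree at most $d$, there are a regular system $\bG = (G_1, \ldots, G_m)$ with $m \leq C(d,R)$, and polynomials $\Phi_r \in \QQ[y_1, \ldots, y_m]$, with
\begin{equation}
\label{composition}
F_r = \Phi_r(G_1, \ldots, G_m) \ \ (1 \leq r \leq R).
\end{equation}
If $y_i$ is given the weight $\ell_i = \deg G_i$, then $\Phi_r$ is weighted homogeneous of weight $\deg F_r$.
\end{prop}

\begin{proof}
We begin with $\bG = \bF$, and modify $\bG$ without ever making the algebra $\QQ[\bG]$ smaller. Let $r_{\ell}$ be the current number of forms of degree $\ell$, and let $m = \sum r_{\ell}$. If the linear forms are dependent, we discard a redundant one.

Suppose that $\cB(\bG_{\ell}) < \rho_d(m)$ for some $\ell \geq 2$. The set $V^*_{\bG_{\ell}}$ is the union of the sets $V^*_{\bl \cdot \bG_{\ell}}$ over $\bl \in \PP^{r_{\ell}-1}$. By the theorem on the dimension of fibres, there is a non-zero $\bl \in \overline{\QQ}^{\, r_{\ell}}$ with
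$$
\cB(\bl \cdot \bG_{\ell}) \leq \cB(\bG_{\ell}) + r_{\ell} - 1 < \rho_d(m) + m.
$$
The same bound holds for each Galois conjugate of $\bl$. The span of these conjugates is defined over $\QQ$. It therefore contains a non-zero rational vector $\boldsymbol{\mu}$, which is a linear combination of at most $m$ conjugates. The set $V^*_{\boldsymbol{\mu} \cdot \bG_{\ell}}$ contains the intersection of the corresponding singular loci. As these are cones, we obtain
$$
\cB(\boldsymbol{\mu} \cdot \bG_{\ell}) \leq m(\rho_d(m) + m).
$$
By Lemma \ref{lem h}, we have $\boldsymbol{\mu} \cdot \bG_{\ell} = U_1V_1 + \ldots + U_hV_h$ with $h$ bounded in terms of $d$ and $m$. We remove from $\bG_{\ell}$ one form whose coefficient in $\boldsymbol{\mu}$ is non-zero, and adjoin the forms $U_i$ and $V_i$, which have degree less than $\ell$.

Each of these steps decreases $(r_d, \ldots, r_1)$ in the lexicographic order, and leads to one of finitely many tuples determined by the previous tuple. By induction on this well-ordering, the process ends with a regular system whose size is bounded in terms of $d$ and $R$. This gives (\ref{composition}), and we may replace $\Phi_r$ by its portion of weight $\deg F_r$.
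\end{proof}

\section{Fibres of a regular system}
\label{sec fibres}

In this section $\bG = (G_1, \ldots, G_m)$ is a regular system, which we regard as a map $\mathbb{A}^n \to \mathbb{A}^m$. Let $\Sigma \subseteq \mathbb{A}^n$ be the locus where the full Jacobian matrix of $\bG$ has rank less than $m$. It is a closed cone defined over $\QQ$, or empty. If all the $G_i$ are linear, then $\Sigma$ is empty and the results of this section are elementary. In the proofs we therefore assume that some $G_i$ is not linear, which implies $n \geq \rho_d(m)$.

\begin{lem}
\label{lem Sigma}
The codimension of $\Sigma$ is at least $\beta(d,m) + 2$.
\end{lem}

\begin{proof}
For non-zero $\bl \in \CC^m$, let $\Sigma_{\bl}$ be the set of $\bx \in \CC^n$ with $\sum_i \lambda_i \nabla G_i(\bx) = \mathbf{0}$. Let $\ell$ be the largest degree $\ell_i$ for which $\lambda_i \neq 0$. If $\ell = 1$, then $\Sigma_{\bl}$ is empty. Otherwise the portions of degree $\ell - 1$ of the defining equations are given by $\sum_{\ell_i = \ell} \lambda_i \nabla G_i(\bx)$. Hence the points at infinity of $\Sigma_{\bl}$ lie in the projectivization of $V^*_{\bG_{\ell}}$, and so
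$$
\dim \Sigma_{\bl} \leq \dim V^*_{\bG_{\ell}} \leq n - \rho_d(m).
$$
Since $\Sigma$ is the union of the sets $\Sigma_{\bl}$ over $\bl \in \PP^{m-1}$, its dimension is at most $n - \rho_d(m) + m - 1$. The lemma now follows from (\ref{def rho}).
\end{proof}

\begin{lem}
\label{lem local}
Let $k$ be $\QQ_p$ or $\CC$. For every $\bc \in k^m$ there is $\bx \in k^n \setminus \Sigma$ with $\bG(\bx) = \bc$.
\end{lem}

\begin{proof}
By Lemma \ref{lem Sigma}, a general rational subspace of dimension $\beta(d,m) + 1$ contains no non-zero point of $\Sigma$. On this subspace $\bG$ has a non-trivial zero $\boldsymbol{\xi}$ over $k$. This follows from Lemma \ref{lem Brauer} when $k = \QQ_p$, and from $\beta(d,m) \geq m$ when $k = \CC$. The map $\bG$ is a submersion at $\boldsymbol{\xi}$, so $\bG(k^n \setminus \Sigma)$ contains a neighbourhood of $\mathbf{0}$. Thus for small $t \in k^{\times}$ there is $\bx' \in k^n \setminus \Sigma$ with $G_i(\bx') = t^{\ell_i}c_i$ for all $i$. We take $\bx = t^{-1}\bx'$.
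\end{proof}

The point of Lemma \ref{lem local} is that it holds for every $\bc$. We may therefore choose a rational value of $\bG$ by approximation at finitely many places, with no control over the remaining primes.

\begin{prop}
\label{prop lift}
Let $S$ be a finite set of places containing $\infty$, let $\bx_v \in \QQ_v^n \setminus \Sigma$ for $v \in S$, and let $\varepsilon > 0$. Then there is $\delta > 0$ with the following property. For every $\bc \in \QQ^m$ with $|\bc - \bG(\bx_v)|_v < \delta$ $(v \in S)$, there is $\bx \in \QQ^n$ such that
$$
\bG(\bx) = \bc \ \ \text{ and } \ \ |\bx - \bx_v|_v < \varepsilon \ \ (v \in S).
$$
\end{prop}

\begin{proof}
The map $\bG$ is a submersion at each $\bx_v$. Hence if $\delta$ is small, there are points $\bx'_v \in \QQ_v^n \setminus \Sigma$ $(v \in S)$ with $\bG(\bx'_v) = \bc$ and $|\bx'_v - \bx_v|_v < \varepsilon/2$. For $p \notin S$, Lemma \ref{lem local} gives $\bx'_p \in \QQ_p^n \setminus \Sigma$ with $\bG(\bx'_p) = \bc$.

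Let $\bU$ be the system in $n+1$ variables obtained by clearing denominators in the forms
$$
G_i(\bx) - c_ix_0^{\ell_i} \ \ (1 \leq i \leq m).
$$
Up to scaling of rows, the Jacobian matrix of $\bU$ is that of $\bG$ with one column added. It follows that the linear forms of $\bU$ are independent, that $\cB(\bU_{\ell}) \geq \cB(\bG_{\ell})$ for $\ell \geq 2$, and that $(1, \bx'_v)$ is a non-singular zero of $\bU$ for every $v$.

Let $\boldsymbol{\xi}_v$ be a non-zero multiple of $(1, \bx'_v)$ which lies in $\ZZ_p^{n+1}$ if $v = p$, and in $(-1,1)^{n+1}$ if $v = \infty$. Take $M = \prod_{p \in S} p^j$ with $j$ large, and choose $\mathbf{m}_0 \in \ZZ^{n+1}$ congruent to $\boldsymbol{\xi}_p$ modulo $p^j$ for each $p \in S$. Let $\mathfrak{B}$ be a small box centred at $\boldsymbol{\xi}_{\infty}$. For large $P$, Theorem \ref{thm BHB} provides an integral zero $(z_0, \bz) \in P\mathfrak{B}$ of $\bU$ which is congruent to $\mathbf{m}_0$ modulo $M$.

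The first coordinate of each $\boldsymbol{\xi}_v$ is non-zero. So if $j$ is large enough and $\mathfrak{B}$ is small enough, then $z_0 \neq 0$ and $|\bz/z_0 - \bx'_v|_v < \varepsilon/2$ for all $v \in S$. The point $\bx = \bz/z_0$ has the required properties.
\end{proof}

If $\bG$ is followed by a polynomial automorphism of $\mathbb{A}^m$ defined over $\QQ$, then $\Sigma$ is unchanged, and Lemma \ref{lem local} and Proposition \ref{prop lift} remain true. We are thus free to make such changes of the coordinates $\by$ in (\ref{composition}).

\section{Proofs of Theorems \ref{main thm} and \ref{thm dichotomy}}
\label{sec proofs}

We write $\bF = \boldsymbol{\Phi}(\bG)$ as in Proposition \ref{prop reg}, and first deal with the case where the equations $\boldsymbol{\Phi} = \mathbf{0}$ can be solved by linear algebra.

\begin{lem}
\label{lem linear}
Suppose that $n > R$ and that $V_{\bF}$ is irreducible over $\QQ$. Suppose also that, possibly after a polynomial change of coordinates, there is a partition $\by = (\by', \by'')$, with $\by''$ consisting of $R$ variables, such that
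$$
\boldsymbol{\Phi}(\by) = A(\by')\by'' + \mathbf{b}(\by'),
$$
where $A$ is an $R \times R$ matrix of polynomials whose determinant is not identically zero. Then conclusions $(1)$ and $(2)$ of Theorem \ref{main thm} hold.
\end{lem}

\begin{proof}
Let
$$
Y^{\circ} = \{ \by : \boldsymbol{\Phi}(\by) = \mathbf{0}, \ \det A(\by') \neq 0 \}
\ \ \text{ and } \ \
V^{\circ} = \bG^{-1}(Y^{\circ}) \setminus \Sigma.
$$
The projection $\by \mapsto \by'$ identifies $Y^{\circ}$ with a non-empty open subset of $\mathbb{A}^{m-R}$. In particular, $Y^{\circ}(\QQ)$ is dense in $\prod_{v \in S} Y^{\circ}(\QQ_v)$ for every finite set $S$. The set $V^{\circ}$ is open in $V_{\bF}$, and by the chain rule it consists of non-singular zeros. By Lemma \ref{lem local} it has a $\QQ_p$-point for every $p$. Since $V_{\bF}$ is irreducible, $V^{\circ}$ is dense in $V_{\bF}$.

It follows that the projective scheme $\bF = \mathbf{0}$ is a generically reduced complete intersection. A general real linear space of dimension $R$ in $\PP^{n-1}$ meets it in $\prod_r \deg F_r$ distinct points, all of them non-singular. If this number is odd, one of the points is real. This proves $(1)$.

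For $(2)$, let $\bx_v$ $(v \in S)$ be non-singular zeros, where we may assume $\infty \in S$. After a small perturbation, each $\bx_v$ lies in $V^{\circ}$. Then $\bG(\bx_v) \in Y^{\circ}(\QQ_v)$, so we can find $\bc \in Y^{\circ}(\QQ)$ as close as we please to all the points $\bG(\bx_v)$. Proposition \ref{prop lift} gives $\bx \in \QQ^n$ close to each $\bx_v$ with $\bG(\bx) = \bc$, and then $\bF(\bx) = \boldsymbol{\Phi}(\bc) = \mathbf{0}$.
\end{proof}

The regularization gives no direct information about $\boldsymbol{\Phi}$. The following lemma shows that its dependence on the variables of large weight can be read off from the polars of $\bF$.

\begin{lem}
\label{lem pol}
Let $2 \leq e \leq d$ and $\ba \in \CC^n$. If $\cB(\bF^{[e]}_{\ba}) > dm$, then the matrix
\begin{equation}
\label{matrix}
\left( \frac{\partial \Phi_r}{\partial y_i}(\bG(\ba)) \right)_{1 \leq r \leq R, \ \ell_i \geq e}
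\end{equation}
has rank $R$.
\end{lem}

\begin{proof}
Let $G^{[j]}_i$ be the polar of $G_i$ of degree $j$ at $\ba$, and let $J \subseteq \CC[\bx]$ be the ideal generated by the forms $G_i^{[j]}$ with $1 \leq i \leq m$ and $1 \leq j \leq \ell_i$. There are at most $dm$ of these, so the zero set $Z$ of $J$ is a cone of codimension at most $dm$. We have
$$
G_i(\ba + \bx) - G_i(\ba) = \sum_{j=1}^{\ell_i} G_i^{[j]}(\bx) \in J.
$$
We expand $\Phi_r$ about $\bG(\ba)$ in the identity $F_r(\ba + \bx) = \Phi_r(\bG(\ba + \bx))$, and take the portion of degree $e$. Since $J^2$ is a homogeneous ideal, we obtain
$$
(F_r)^{[e]}_{\ba} \equiv \sum_{\ell_i \geq e} \frac{\partial \Phi_r}{\partial y_i}(\bG(\ba)) \, G_i^{[e]} \pmod{J^2}.
$$
If the rows of (\ref{matrix}) are dependent, then a non-trivial linear combination of the polars $(F_r)^{[e]}_{\ba}$ lies in $J^2$. The gradient of this combination vanishes on $Z$. Hence $Z \subseteq V^*_{\bF^{[e]}_{\ba}}$, and so $\cB(\bF^{[e]}_{\ba}) \leq dm$.
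\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
We apply Proposition \ref{prop reg} with $d = 2e-1$, and we assume
$$
\cB(\bF^{[e]}_{\ba}) > R + d \, C(d,R),
$$
so that in particular $n > R$. Let $\bu$ denote the variables $y_i$ of weight less than $e$. Each $\Phi_r$ has weight less than $2e$, so none of its monomials has two factors of weight at least $e$. Therefore
\begin{equation}
\label{linear shape}
\Phi_r(\by) = \sum_{\ell_i \geq e} A_{r,i}(\bu) \, y_i + B_r(\bu) \ \ (1 \leq r \leq R).
\end{equation}
By Lemma \ref{lem pol}, some $R \times R$ minor of the matrix $(A_{r,i})$ is not identically zero. We let $\by''$ be the variables which index the columns of this minor, and apply Lemma \ref{lem linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm dichotomy}]
Since $F$ is irreducible, we have $n \geq 2$. Let $C(d) = C(d,1)$ and $e = \lfloor d/2 \rfloor + 1$, and write $F = \Phi(\bG)$. Then $\Phi$ has the shape (\ref{linear shape}). If some coefficient $A_{1,i}$ is non-zero, then Lemma \ref{lem linear} applies with $\by'' = y_i$. Otherwise $F$ is a polynomial in those $G_i$ whose degree is at most $d/2$.
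\end{proof}

\section{Quartic forms}
\label{sec quartic}

For a smooth projective variety $Z$ over $\QQ$, the \emph{Brauer--Manin set} consists of the points of $\prod_v Z(\QQ_v)$ which are orthogonal to $\Br Z$. We say that $Z$ \emph{satisfies} (BM) if $Z(\QQ)$ is dense in this set. We use the following standard facts, for which we refer to \cite{CTS}. The evaluation of a Brauer class is locally constant on $Z(\QQ_v)$. A dominant rational map between smooth projective varieties induces a pull-back map on Brauer groups. If $Z$ is geometrically rational, then $\Br Z$ is finite modulo constant classes, and the property (BM) depends only on the birational class of $Z$.

We also need two deeper results.

\begin{thm}[{\cite[Theorem 8.11]{CSS}}]
\label{thm CSS}
Let $a \in \QQ^{\times}$, and let $g \in \QQ[t]$ be separable of degree $3$ or $4$. Then the smooth projective models of the surface $z_1^2 - az_2^2 = g(t)$ satisfy \textup{(BM)}.
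\end{thm}

\begin{thm}[{\cite{H}, see also \cite[Corollary 9.25]{HW}}]
\label{thm Harari}
Let $Z$ be a smooth, projective, geometrically integral variety over $\QQ$, and let $Z \to \PP^k$ be a dominant morphism whose generic fibre is geometrically integral and geometrically rational. Suppose that every fibre contains a non-empty geometrically integral open subscheme, and that the smooth fibres above the rational points of some dense open subset of $\PP^k$ satisfy \textup{(BM)}. Then $Z$ satisfies \textup{(BM)}.
\end{thm}

The following is a standard application of Harari's theorem.

\begin{lem}
\label{lem Chatelet}
Let $c_1, c_2 \in \QQ^{\times}$, and let $f$ be a non-zero rational quartic form in $s \geq 1$ variables. Then the affine variety
$$
W : \ c_1z_1^2 + c_2z_2^2 + f(u_1, \ldots, u_{s-1}, 1) = 0
$$
is geometrically rational, and its smooth projective models satisfy \textup{(BM)}.
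\end{lem}

\begin{proof}
Over $\overline{\QQ}$ the form $c_1z_1^2 + c_2z_2^2$ is equivalent to $z_1z_2$, which gives the first assertion.

If $s = 1$, then $W$ is a conic. If $s = 2$, we may remove square factors from $f(u_1,1)$ by a birational transformation. What remains is either a surface as in Theorem \ref{thm CSS} or a geometrically integral quadric. Conics and quadrics satisfy the Hasse principle and weak approximation on their smooth loci, so the lemma holds for $s \leq 2$.

Let $s \geq 3$. A linear change of the variables of $f$ does not alter the birational class of $W$, so we may assume $f(1,0,\ldots,0) \neq 0$. Write $\bu = (t, \bw)$. The equation
$$
c_1z_1^2 + c_2z_2^2 + f(t, \bw) = 0
$$
defines a hypersurface, birational to $W$, in the total space of the vector bundle $\mathcal{O}(1) \oplus \mathcal{O}(2)^2$ over $\PP^{s-2}$. Here $\bw$ gives the homogeneous coordinates on the base. For every $\bw$ the polynomial $f(t,\bw)$ has degree $4$ in $t$. Thus every fibre is a geometrically integral and geometrically rational surface, and the projection to $\PP^{s-2}$ is flat.

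By resolution of singularities, the open set on which this projection is smooth embeds as a dense open subset of a smooth projective variety $Z$ over $\PP^{s-2}$. Each fibre of $Z$ then contains a non-empty geometrically integral open subscheme. The general fibres above rational points satisfy (BM) by the case $s = 2$, and Theorem \ref{thm Harari} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm quartic}]
Let $n_0 = C(4,1)$, and write $F = \Phi(\bG)$ as in Proposition \ref{prop reg}. If $\Phi$ involves a variable of weight $3$ or $4$, then $(i)$ holds by Lemma \ref{lem linear}. We may therefore assume that it involves only the variables $\bu = (u_1, \ldots, u_s)$ of weight $1$ and $(z_1, \ldots, z_b)$ of weight $2$. We diagonalize the portion which is quadratic in the $z_i$, and complete the squares. This is a polynomial change of coordinates which preserves the weights, and it gives
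$$
\Phi = \sum_{i=1}^{\kappa} c_iz_i^2 + \sum_{i = \kappa+1}^{b} a_i(\bu) z_i + f(\bu),
$$
where $c_i \in \QQ^{\times}$, the $a_i$ are quadratic forms, and $f$ is a quartic form. If some $a_i$ is non-zero, then $(i)$ again holds by Lemma \ref{lem linear}. We are left with
$$
F = c_1Q_1^2 + \ldots + c_{\kappa}Q_{\kappa}^2 + f(L_1, \ldots, L_s),
$$
where $Q_i$ and $L_i$ are the components of $\bG$ which correspond to $z_i$ and $u_i$. None of these components is zero, by Lemma \ref{lem local}. Since $s \leq n_0 < n$ and $X$ is not a cone, we have $\kappa \geq 1$. If $\kappa = 1$, we are in case $(iii)$. Note that $\Sigma$ does not contain $V_F$, by Lemma \ref{lem Sigma}.

\smallskip
Case 1: $\kappa \geq 3$. We prove $(i)$. Put $q(\bz) = c_1z_1^2 + \ldots + c_{\kappa}z_{\kappa}^2$. Let non-singular zeros $\bx_v$ and a finite set $S$ be given. We enlarge $S$ so that it contains $\infty$ and the finitely many primes at which $q$ is anisotropic. After a small perturbation, we have $\bx_v \notin \Sigma$ and $Q_1(\bx_v) \neq 0$ for $v \in S$. Let $\bu_v$ and $\bz_v$ be the values of $(L_1, \ldots, L_s)$ and $(Q_1, \ldots, Q_{\kappa})$ at $\bx_v$.

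Choose $\bu \in \QQ^s$ very close to $\bu_v$ for all $v \in S$, and consider the quadric
\begin{equation}
\label{quadric}
q(\bz) = -f(\bu).
\end{equation}
For $v \in S$ it has a smooth point close to $\bz_v$, because $\nabla q(\bz_v) \neq \mathbf{0}$. For $v \notin S$ it has a smooth point because $q$ is isotropic and non-degenerate. By the Hasse--Minkowski theorem, (\ref{quadric}) has a smooth rational point. It is therefore a rational variety, and it has a rational point $\bz$ close to $\bz_v$ for all $v \in S$.

The other coordinates of $\by$ do not occur in $\Phi$, and we approximate them freely. In this way we obtain $\bc \in \QQ^m$ with $\Phi(\bc) = 0$, arbitrarily close to $\bG(\bx_v)$ for all $v \in S$. Now $(i)$ follows from Proposition \ref{prop lift}.

\smallskip
Case 2: $\kappa = 2$. We prove $(ii)$. As $F$ is absolutely irreducible, we have $f \neq 0$. Let $W$ be as in Lemma \ref{lem Chatelet}, and let $\widetilde{X}$ and $\widetilde{W}$ be smooth projective models of $X$ and $W$. We identify the open subset $L_s \neq 0$ of $X$ with $V_F \cap \{ L_s = 1 \}$. On this set the morphism
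$$
\pi = (Q_1, Q_2, L_1, \ldots, L_{s-1})
$$
takes values in $W$, and it is surjective by Lemma \ref{lem local} with $k = \CC$. Choose a non-empty open subset $W^{\circ}$ common to $W$ and $\widetilde{W}$. Then choose a non-empty open subset $X^{\circ}$ common to $X$ and $\widetilde{X}$, which is contained in $\pi^{-1}(W^{\circ}) \setminus \Sigma$. Let $\alpha_1, \ldots, \alpha_j$ generate $\Br \widetilde{W}$ modulo constant classes. The classes $\pi^*\alpha_i$ belong to $\Br \widetilde{X}$.

Let $(\bx_v)$ be a point of the Brauer--Manin set of $\widetilde{X}$, and let $S$ be a finite set of places containing $\infty$. For every place $v$ we move $\bx_v$ into $X^{\circ}$, by an amount so small that the values of the $\pi^*\alpha_i$ do not change. Then $(\pi(\bx_v))$ is orthogonal to each $\alpha_i$, and so it lies in the Brauer--Manin set of $\widetilde{W}$. By Lemma \ref{lem Chatelet}, there is a point of $W^{\circ}(\QQ)$ arbitrarily close to $\pi(\bx_v)$ for all $v \in S$.

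We extend this point to a vector $\bc \in \QQ^m$ by setting $u_s = 1$ and approximating the coordinates which do not occur in $\Phi$. Then $\Phi(\bc) = 0$, and $\bc$ is close to $\bG(\bx_v)$ for all $v \in S$. Proposition \ref{prop lift} gives a point of $X^{\circ}(\QQ)$ close to $\bx_v$ for all $v \in S$. Hence $\widetilde{X}$ satisfies (BM).
\end{proof}

\section{Conclusions and further remarks}
\label{sec concln}

We first show that the range of degrees in Theorem \ref{main thm} is the correct one.

\begin{prop}
\label{prop sharp}
Let $d \geq 4$, $e = \lfloor d/2 \rfloor$ and $n \geq 4$. Put
$$
F = x_1^{d-2e}(x_3^e + \ldots + x_n^e)^2 - x_1^d - x_2^d
\ \ \text{ and } \ \ \ba = (1,0,1,0,\ldots,0).
$$
Then $F$ is absolutely irreducible, $\ba$ is a non-singular zero of $F$, and $\cB(F^{[e]}_{\ba}) \geq n-3$. However, the rational zeros of $F$ are not Zariski dense in $V_F$. In particular, weak approximation fails.
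\end{prop}

\begin{proof}
Let $H = x_3^e + \ldots + x_n^e$. We have
$$
-F = x_2^d - x_1^{d-2e}(H - x_1^e)(H + x_1^e).
$$
The form $H - x_1^e$ is irreducible over $\CC$, so $F$ is irreducible by Eisenstein's criterion. Also $F(\ba) = 0$ and $(\partial F/\partial x_3)(\ba) = 2e$. On expanding $F(\ba + \bx)$ we find
$$
F^{[e]}_{\ba} = 2(x_4^e + \ldots + x_n^e) + (\text{a form in } x_1, x_2, x_3),
$$
which has Birch rank at least $n-3$.

A rational zero of $F$ with $x_1 \neq 0$ gives the rational point $(t,y) = (x_2/x_1, H/x_1^e)$ on the curve $y^2 = 1 + t^d$. This curve has finitely many rational points, by Fermat's descent when $d = 4$, and by the theorem of G. Faltings \cite{F} when $d \geq 5$. Thus the rational zeros of $F$ lie on finitely many hyperplanes.
\end{proof}

These forms are polynomials in three forms of degree at most $\lfloor d/2 \rfloor$. By Lemma \ref{lem pol}, whose proof does not use regularity, they are not polynomials in boundedly many forms of smaller degree. So the threshold $d/2$ in Theorem \ref{thm dichotomy} is also sharp.

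Next we show that case $(ii)$ of Theorem \ref{thm quartic} cannot be absorbed into case $(i)$. Let $Q_1$ and $Q_2$ be non-degenerate quadratic forms, isotropic over $\QQ$, in two sets of variables which partition $x_3, \ldots, x_n$. Put
$$
F = Q_1^2 + Q_2^2 - (x_1^2 - 2x_2^2)(3x_2^2 - x_1^2).
$$
This defines a geometrically integral hypersurface which is not a cone. V. A. Iskovskikh \cite{I} showed that the surface $z_1^2 + z_2^2 = (t^2-2)(3-t^2)$ has smooth points over every $\QQ_v$, but no rational point. The local points lift to non-singular zeros of $F$. On the other hand, a rational zero of $F$ must have $x_2 = 0$. It then satisfies $x_1 = Q_1 = Q_2 = 0$, and so it is singular. The smooth Hasse principle therefore fails for all large $n$.

In case $(iii)$, take $L_i = x_i$ and $Q_1 = x_{s+1}x_{s+2} + x_{s+3}^2 + \ldots + x_n^2$. On solving $Q_1 = z$ for $x_{s+1}$, we see that $X$ is birational to the product of an affine space and the double cover $c_1z^2 + f(\bu) = 0$ of $\PP^{s-1}$. For non-singular $f$ this cover is a curve of genus one when $s = 2$, and a del Pezzo surface of degree two when $s = 3$. A treatment of case $(iii)$ would have to include these varieties, and a large number of variables is of no help there.

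Finally, the constants which arise from Proposition \ref{prop reg} grow extremely fast with the degree. It would be interesting to know whether Theorem \ref{main thm} holds under a bound on $\cB(\bF^{[e]}_{\ba})$ which is singly exponential in $e$, as in Theorem \ref{Birch}.

\begin{thebibliography}{99}

\bibitem{AH} T. Ananyan and M. Hochster, `Small subalgebras of polynomial rings and Stillman's conjecture', \textit{J. Amer. Math. Soc.} 33 (2020), 291--309.

\bibitem{BL} B. Baily and A. Lampert, `Strength is bounded linearly by Birch rank', preprint (2024).

\bibitem{BDS} A. Bik, J. Draisma and A. Snowden, `Two improvements in Birch's theorem on forms', preprint (2024).

\bibitem{B2} B. J. Birch, `Forms in many variables', \textit{Proc. Roy. Soc. Ser. A} 265 (1962), 245--263.

\bibitem{Br} R. Brauer, `A note on systems of homogeneous algebraic equations', \textit{Bull. Amer. Math. Soc.} 51 (1945), 749--755.

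\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, `Forms in many variables and differing degrees', \textit{J. Eur. Math. Soc.} 19 (2017), 357--394.

\bibitem{BP} T. D. Browning and S. Prendiville, `Improvements in Birch's theorem on forms in many variables', \textit{J. Reine Angew. Math.} 731 (2017), 203--234.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, `Points rationnels sur les fibrations', in \textit{Higher dimensional varieties and rational points (Budapest, 2001)}, Springer, Berlin, 2003, 171--221.

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, `Intersections of two quadrics and Ch\^atelet surfaces, I, II', \textit{J. Reine Angew. Math.} 373 (1987), 37--107, and 374 (1987), 72--168.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \textit{The Brauer--Grothendieck group}. Springer, Cham, 2021.

\bibitem{CM} B. Cook and \'A. Magyar, `Diophantine equations in the primes', \textit{Invent. Math.} 198 (2014), 701--737.

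\bibitem{DW1} Y. Diao and L. Wurzinger, `Improved bounds in Birch's theorem for forms in many variables', arXiv:2609.00757.

\bibitem{DW2} Y. Diao and L. Wurzinger, `Forms and polynomial covers in many variables', arXiv:2611.33114.

\bibitem{F} G. Faltings, `Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern', \textit{Invent. Math.} 73 (1983), 349--366.

\bibitem{H} D. Harari, `Fl\`eches de sp\'ecialisations en cohomologie \'etale et applications arithm\'etiques', \textit{Bull. Soc. Math. France} 125 (1997), 143--166.

\bibitem{HW} Y. Harpaz and O. Wittenberg, `On the fibration method for zero-cycles and rational points', \textit{Ann. of Math.} (2) 183 (2016), 229--295.

\bibitem{I} V. A. Iskovskikh, `A counterexample to the Hasse principle for systems of two quadratic forms in five variables', \textit{Mat. Zametki} 10 (1971), 253--257.

\bibitem{LZ} A. Lampert and T. Ziegler, `On rank in algebraic closure', \textit{Selecta Math. (N.S.)} 30 (2024).

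\bibitem{LS} D. B. Leep and W. M. Schmidt, `Systems of homogeneous equations', \textit{Invent. Math.} 71 (1983), 539--549.

\bibitem{MV} O. Marmon and P. Vishe, `On the Hasse principle for quartic hypersurfaces', \textit{Duke Math. J.} 168 (2019), 2727--2799.

\bibitem{S} W. M. Schmidt, `The density of integer points on homogeneous varieties', \textit{Acta Math.} 154 (1985), 243--296.

\bibitem{Sk} C. M. Skinner, `Forms over number fields and weak approximation', \textit{Compositio Math.} 106 (1997), 11--29.

\bibitem{SJ} M. Swarbrick Jones, `Weak approximation for cubic hypersurfaces of large dimension', \textit{Algebra Number Theory} 7 (2013), 1353--1363.

\end{thebibliography}
\end{document}
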